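\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{Question}{Question}
\newtheorem*{Question*}{Question}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\B{\mathcal{B}}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Almost conformal Anosov diffeomorphisms]{Anosov diffeomorphisms that are almost conformal in the unstable direction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the conjectures that every Anosov diffeomorphism is transitive and is topologically conjugate to an automorphism of an infranilmanifold. We give a positive answer to the following case of them.
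\begin{Question*}
Do both conjectures hold if each periodic orbit has only one positive Lyapunov exponent, which may change from orbit to orbit?
\end{Question*}
Nothing is assumed about the manifold, the dimensions or the stable exponents. The proof covers a $C^1$-open class of diffeomorphisms that contains those of codimension one. It shows that in the pinching condition of Brin and Manning, the width of the whole unstable spectrum can be replaced by a multiple of its largest width along a single orbit. For transitive diffeomorphisms this can be done on both bundles at once.
\end{abstract}

\maketitle

\section{Introduction}

The diffeomorphisms that are hyperbolic on the whole of a closed connected manifold $M$ were singled out by Anosov \cite{A}, and Smale \cite{S} asked for their classification. Recall that $f:M\to M$ is \emph{Anosov} when:
\begin{itemize}
\item there is a continuous $Df$-invariant splitting $TM=E^s\oplus E^u$;
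\item some iterate of $Df$ contracts $E^s$ and expands $E^u$.
\end{itemize}
We write $s$ and $u$ for the dimensions of the two bundles. We call $f$ \emph{algebraic} if it is topologically conjugate to a hyperbolic affine automorphism of an infranilmanifold. The two main problems go back to Smale \cite{S} and Franks \cite{Fr}.

\begin{Question}\label{q1}
Is every Anosov diffeomorphism transitive?
\end{Question}

\begin{Question}\label{q2}
Is every Anosov diffeomorphism algebraic?
\end{Question}

Both answers are positive if $M$ is an infranilmanifold (Franks and Manning \cite{Fr,Ma}), and if $u=1$ or $s=1$ (Franks and Newhouse \cite{Fr,N}). The other classical case is defined by growth rates. For an invertible linear map $T$ let $m(T)=\|T^{-1}\|^{-1}$, and put
\begin{gather*}
\chi^u_-=\lim_{n\to\infty}\frac1n\min_x\log m(Df^n|_{E^u(x)}),\qquad
\chi^u_+=\lim_{n\to\infty}\frac1n\max_x\log \|Df^n|_{E^u(x)}\|,\\
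\kappa^u=\lim_{n\to\infty}\frac1n\max_x\log\frac{\|Df^n|_{E^u(x)}\|}{m(Df^n|_{E^u(x)})}.
\end{gather*}
The same formulas for $f^{-1}$ and $E^s$ define $\chi^s_-$, $\chi^s_+$ and $\kappa^s$. Brin \cite{B} and Brin and Manning \cite{BM} answered the two questions when the intervals $[\chi^u_-,\chi^u_+]$ and $[\chi^s_-,\chi^s_+]$ are short. Nekrashevych \cite{Ne} improved this and extended it to Smale spaces. In terms of the rates above, his theorem applies when
\begin{equation}\label{pinched}
(\chi^u_+-\chi^u_-)(\chi^s_+-\chi^s_-)<\chi^u_-\chi^s_- .
\end{equation}

Condition \eqref{pinched} compares different orbits. The number $\kappa^u$ only compares directions along the same orbit, and it can be much smaller than $\chi^u_+-\chi^u_-$. Several classes with $\kappa^u=0$ have been classified by means of invariant geometric structures. Ghys \cite{Gh} treated transitive holomorphic maps whose unstable bundle has complex dimension one. Kalinin and Sadovskaya \cite{KS1} and Fang \cite{Fa} treated smooth maps that are uniformly quasiconformal on both bundles, and are transitive or preserve volume. The work closest to ours is \cite{KS2}. It studies transitive maps with one positive and one negative exponent on each periodic orbit. It classifies them when $u=s=2$, volume is preserved and the periodic derivatives are diagonalizable.

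These results leave the following questions.
\begin{itemize}
\item Does the theorem of Franks and Newhouse hold with one unstable \emph{exponent} in place of one unstable \emph{dimension}?
\item Is it enough that $\kappa^u$ be small?
\item Is there a pinching theorem in which the largest rates $\chi^u_+$ and $\chi^s_+$ do not appear?
\end{itemize}

We answer all three. The first answer is the following.

\begin{mainthm}\label{main1}
Let $f$ be a $C^{1+\alpha}$ Anosov diffeomorphism. Suppose that for every periodic point $p=f^n(p)$, all the eigenvalues of $Df^n|_{E^u(p)}$ have the same modulus, which may depend on $p$. Then $f$ is transitive and algebraic.
\end{mainthm}

It is the case $\kappa^u=0$ of a quantitative statement. Put
$$\sigma^u=4\Big(1-\frac1u\Big)\kappa^u,\qquad \sigma^s=4\Big(1-\frac1s\Big)\kappa^s .$$
In Sections \ref{sec:trans} and \ref{sec:prod} we prove:

\begin{mainthm}\label{main2}
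Let $f$ be a $C^1$ Anosov diffeomorphism with
$$\sigma^u\,(\chi^s_+-\chi^s_-)<\chi^u_-\chi^s_- .$$
Then $f$ is transitive and algebraic.
\end{mainthm}

If transitivity is known, the same proof answers the third question.

\begin{mainthm}\label{main3}
Let $f$ be a transitive $C^1$ Anosov diffeomorphism with $\sigma^u\sigma^s<\chi^u_-\chi^s_-$. Then $f$ is algebraic. This holds in particular if
$$\kappa^u\le\tfrac14\chi^u_-\quad\text{and}\quad\kappa^s\le\tfrac14\chi^s_- .$$
\end{mainthm}

The strict inequalities in Theorems \ref{main2} and \ref{main3} are $C^1$-open. In Section \ref{sec:ex} we give maps that satisfy both, and for which \eqref{pinched} fails by an arbitrarily large factor. We do not settle Questions \ref{q1} and \ref{q2} for general Anosov diffeomorphisms.

Our plan comes from an argument of da Luz \cite{dL}, which builds on Ma\~n\'e \cite{M}. She iterates the local product along chains of nearby points, and shows that certain locally maximal sets absorb a whole unstable leaf and therefore fill the manifold. The iteration can continue as long as the holonomies keep sizes under control. In \cite{dL} this control comes from a linear map, or from a semiconjugacy to one. We apply the same scheme to the basin of an attractor, but we have no linear model.

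The substitute is the estimate of Section \ref{sec:ball}, which is the new step. A stable holonomy preserves the Margulis measure, so the image of a small ball is thin. It is also close to a map of small quasiconformal distortion, and such a map cannot make a ball both thin and very long.

Some other ingredients are borrowed. Playing a stable estimate against an unstable one is Brin's method \cite{B}. For $u=1$, the use of an invariant transverse measure is close to Hiraide's proof \cite{Hi} of the Franks--Newhouse theorem. The analytic tools are standard in the theory of quasiregular maps \cite{R}. The last step is a theorem of Hammerlindl \cite{Ha}.

\section{Preliminaries}\label{sec:prel}

We write $d^u$ for the distance inside an unstable leaf, and $B^u(x,r)$ and $\overline B^u(x,r)$ for the open and closed balls. The notation for stable leaves is analogous. For subsets of a leaf, topology and diameter always refer to the leaf distance. Leaves are homeomorphic to Euclidean spaces, their closed balls are compact, and any two points of a leaf are joined by a shortest path.

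\begin{theorem}[Hammerlindl \cite{Ha}]\label{ham}
Let $f$ be an Anosov diffeomorphism. Suppose that for all $x,y$ in the universal cover, the lifted leaves $W^u(x)$ and $W^s(y)$ meet in exactly one point $z$, and that $d^u(x,z)+d^s(z,y)$ is bounded by a fixed polynomial in $d(x,y)$. Then $f$ is algebraic.
\end{theorem}

The hypothesis of this theorem is called \emph{polynomial global product structure}. It is the same for $f$ and for its iterates.

\subsection*{Choice of the iterate and of the metric}
Let $f$ satisfy the hypothesis of Theorem \ref{main2} or of Theorem \ref{main3}. Replacing $f$ by $f^N$ multiplies all the rates by $N$, so the hypothesis is preserved. By the spectral decomposition we may therefore assume that $f$ has a topologically mixing attractor $\Lambda$. It is a union of unstable leaves, and its basin
$$\B=\bigcup_{x\in\Lambda}W^s(x)$$
is open. If $f$ is transitive then $\Lambda=\B=M$.

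Take a smooth metric for which $E^s$ and $E^u$ are almost orthogonal. Decrease $\chi^u_-,\chi^s_-$ and increase $\chi^u_+,\chi^s_+,\kappa^u,\kappa^s$ so slightly that the strict inequality of the hypothesis still holds. We keep the same names for these numbers and for the resulting $\sigma^u,\sigma^s$. Pass to a high iterate, and then multiply the metric by a large constant. Then, whenever $d(x,y)\le 10$,
\begin{equation}\label{rates}
e^{\chi^u_-}\le m(Df|_{E^u(x)}),\qquad
\|Df|_{E^u(x)}\|\le \min\big\{e^{\chi^u_+},\ e^{\kappa^u}m(Df|_{E^u(y)})\big\}.
\end{equation}
We also have
\begin{equation}\label{kappa}
\kappa^u\le\sigma^u+\chi^u_- .
\end{equation}
Indeed, $\kappa^u\le\sigma^u$ if $u\ge2$, and if $u=1$ the original $\kappa^u$ was zero.

If the scaling constant is large, the geometry at bounded scale is almost Euclidean. So we may assume the following.
\begin{itemize}
\item For each $x$ there is a $C^1$ embedding $\phi_x$ of $\{v\in\R^u:|v|<20\}$ in $W^u(x)$, with $\phi_x(0)=x$, that changes lengths by a factor of at most $2$.
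\item A stable ball and an unstable ball of radius $10$ meet at most once.
\item If $a\in\overline B^u(x,1)$ and $b\in\overline B^s(x,1)$, then $B^s(a,2)$ meets $B^u(b,2)$ in a point $[a,b]$, which depends continuously on $a$ and $b$. The bracket maps $B^u(x,1)\times B^s(x,1)$ homeomorphically onto an open set containing the ball of $M$ with center $x$ and radius $1/2$.
\end{itemize}
We arrange the same properties, together with \eqref{rates} and \eqref{kappa}, for $f^{-1}$ and $E^s$. From now on $C$ denotes constants that depend only on these choices.

\subsection*{Holonomies}

\begin{definition}
Let $P$ be a subset of an unstable leaf. A \emph{stable holonomy} on $P$ is a continuous map $h$ from $P$ to an unstable leaf such that $h(p)\in W^s(p)$ for all $p$, and whose \emph{displacement} $\sup_p d^s(p,h(p))$ is finite. For an integer $S\ge0$, we say that $h$ has \emph{depth} $S$ if
$$d^s(f^S(p),f^S(h(p)))\le1\quad\text{for all }p\in P.$$
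Unstable holonomies are the stable holonomies of $f^{-1}$.
\end{definition}

We do not require $h$ to be injective. If $h$ has displacement $D$, it has depth $\lceil\log(1+D)/\chi^s_-\rceil$. If $h$ has depth $S$ and $0\le n\le S$, then $f^nhf^{-n}$ has depth $S-n$.

\begin{lemma}\label{unique}
Two stable holonomies on a connected set that agree at one point are equal. In particular, if $P\subset\overline B^u(x,1)$ is connected and contains $x$, and $h$ has depth $0$ on $P$, then $h(p)=[p,h(x)]$ and $\diam h(P)\le4$.
\end{lemma}

\begin{proof}
Let $h_1,h_2$ be the holonomies and let $S$ be a common depth. The set where they agree is closed. If it contains $p_0$ and $p$ is near $p_0$, then $f^S(h_1(p))$ and $f^S(h_2(p))$ both lie in $\overline B^s(f^S(p),1)\cap B^u(f^S(h_1(p_0)),1)$, so they coincide. Hence this set is also open. For the second claim, compare $h$ with $p\mapsto[p,h(x)]$.
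\end{proof}

Thus every holonomy on an open set has locally the form $p\mapsto f^{-S}[f^S(p),b]$. The next estimate is the one behind the classical pinching theorems.

\begin{lemma}\label{crude}
If $h$ is a stable holonomy of depth $S$ on $P=\overline B^u(x,R)$, then
$$\diam h(P)\le C(1+R)\,e^{(\chi^u_+-\chi^u_-)S}.$$
\end{lemma}

\begin{proof}
Join $x$ to $p\in P$ by a shortest path. Its image under $f^S$ is a union of at most $1+Re^{\chi^u_+S}$ arcs of length at most $1$. By Lemma \ref{unique}, $f^Shf^{-S}$ sends each of them to a set of diameter at most $4$. Now apply $f^{-S}$.
\end{proof}

\subsection*{The Margulis measure on the basin}

\begin{theorem}[see Ruelle and Sullivan \cite{RS}]
The unstable leaves of $\Lambda$ carry Borel measures $\mu$ that are finite on compact sets, positive on nonempty open sets, and invariant under local stable holonomies. They satisfy $\mu(f(E))=e^{h_0}\mu(E)$, where $h_0>0$ is the entropy of $f|_\Lambda$.
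\end{theorem}

Every $z\in\B$ has a neighborhood in $W^u(z)$ that is sent into $\Lambda$ by an injective stable holonomy. We pull $\mu$ back by this map. The result does not depend on the choice, by the local form of holonomies. This defines $\mu$ on the part of each unstable leaf that lies in $\B$. It obeys the same scaling rule and is locally preserved by stable holonomies. In particular
\begin{equation}\label{mass}
\mu(h(P))\le\mu(P)
\end{equation}
for every stable holonomy $h$ on an open subset $P\subset\B$ of a leaf. The measure may blow up near the boundary of $\B$, so we need the following bounds.

\begin{lemma}\label{measure}
There are $c_0,\omega>0$ and $\rho\in(0,1)$ such that:
\begin{enumerate}
\item For every $y\in\B$ there is a measure $\nu_y\le\mu$ on $B^u(y,1)\cap\B$, of mass at least $c_0$, with $\nu_y(B^u(z,r))\le Cr^\omega$ for all $z$ and $r$.
\item If $B^u(z,1)\subset\B$, then $\mu(B^u(z,\rho))\le c_0/2$.
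\end{enumerate}
\end{lemma}

\begin{proof}
Cover $\Lambda$ by finitely many product boxes. This shows that $\mu(B^u(z,1/4))$ is defined and bounded for $z$ in a neighborhood of $\Lambda$. Let $Q\subset\B$ be compact. Then $f^n(Q)$ lies in that neighborhood for all large $n$. For such $n$ and for $z\in Q$ we get $\mu(B^u(z,\frac14e^{-\chi^u_+n}))\le Ce^{-h_0n}$. Hence, with $\omega=h_0/\chi^u_+$, there is $r_Q>0$ such that
\begin{equation}\label{frost}
\mu(B^u(z,r))\le Cr^\omega\qquad\text{for }z\in Q,\ r\le r_Q .
\end{equation}

Let $y\in\overline\B$. Since $\B$ is open and is a union of stable leaves, $B^u(y,1/4)\cap\B$ contains a closed unstable ball, which has positive measure. For $y'$ near $y$, local holonomies move this ball into $B^u(y',1)$, and all its images lie in one compact subset of $\B$. As $\overline\B$ is compact, there are a compact set $Q\subset\B$ and $c_0>0$ with $\mu(B^u(y,1)\cap Q)\ge c_0$ for all $y\in\overline\B$. Let $\nu_y$ be the restriction of $\mu$ to this set. The bound in (1) follows from \eqref{frost} for small $r$. For the other values of $r$, cover $B^u(y,1)$ by a bounded number of small balls.

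For (2), suppose that $B^u(z_n,1)\subset\B$ and $z_n\to z$. Then $W^s(z)$ meets $B^u(z_n,1)$ for large $n$, so $z\in\B$. Thus the points considered in (2) lie in a compact subset of $\B$, and \eqref{frost} gives $\rho$.
\end{proof}

\section{The image of a ball under a holonomy}\label{sec:ball}

In this section we replace $\chi^u_+-\chi^u_-$ by $\sigma^u$ in Lemma \ref{crude}, for balls whose interior lies in $\B$. Only unstable rates occur, so we omit their superscript. Integrals with no measure indicated are taken with respect to volume.

We use one Euclidean inequality twice. Let $E\subset\R^u$ be an open ball of radius $r$, let $w$ be a Lipschitz function on $E$, and let $v\in E$. Put
$$E_j(v)=\{v'\in E:|v'-v|<2^{1-j}r\},\qquad j\ge0,$$
and let $w_j(v)$ be the mean of $w$ on $E_j(v)$. Then $w_0$ is the mean on $E$, and $w_j(v)\to w(v)$. The sets $E_j(v)$ are convex and have volume comparable to $(2^{-j}r)^u$. So the inequalities of Poincar\'e and H\"older give
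\begin{equation}\label{means}
|w_{j+1}(v)-w_j(v)|\le C\Big(\int_{E_j(v)}|\nabla w|^u\Big)^{1/u}.
\end{equation}

The first lemma says in what sense a set of small Margulis measure is thin. Such a set may have large volume.

\begin{lemma}\label{thin}
Let $\psi$ be a Lipschitz function with compact support on an unstable leaf. Suppose that the set $\{\psi\ne0\}$ lies in $\B$ and has $\mu$-measure at most $c_0/2$. Then
$$\int|\psi|^u\le C\int|\nabla\psi|^u .$$
\end{lemma}

\begin{proof}
Take $y$ with $\psi(y)\neq0$. Let $E=\{|v|<2\}$ and $w=\psi\circ\phi_y$. We have $B^u(y,1)\subset\phi_y(E)\subset B^u(y,4)$. Let $\nu$ be the restriction of $\nu_y$ to $\{\psi=0\}$, read in this chart. Its mass lies between $c_0/2$ and $C$.

For $\nu$-almost every $v$ we have $w(v)=0$, so $|w_0|\le\sum_j|w_{j+1}(v)-w_j(v)|$. Integrate against $\nu$, and use \eqref{means}, H\"older's inequality and Fubini's theorem:
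$$|w_0|\le C\sum_{j\ge0}\Big(\int\!\!\int_{E_j(v)}|\nabla w|^u\,d\nu(v)\Big)^{1/u}
\le C\sum_{j\ge0}\Big(2^{-j\omega}\int_E|\nabla w|^u\Big)^{1/u}.$$
The series converges. Together with the Poincar\'e inequality for $w-w_0$, this gives
$$\int_{B^u(y,1)}|\psi|^u\le C\int_{B^u(y,4)}|\nabla\psi|^u .$$
Sum over a maximal $1$-separated subset of $\{\psi\ne0\}$. The balls of radius $1$ cover $\{\psi\neq0\}$, and those of radius $4$ have bounded overlap.
\end{proof}

Holonomies need not be differentiable, so we approximate them.

\begin{lemma}\label{smooth}
Let $h$ be a stable holonomy of depth $S$ on $B^u(z,1)$. There is a $C^1$ local diffeomorphism $g:B^u(z,\rho/2)\to W^u(h(z))$ such that:
\begin{enumerate}
\item $d^u(g(p),h(p))\le1$ for all $p$;
\item the image of $g$ is contained in $h(B^u(z,\rho))$;
\item $\|Dg\|\le Ce^{\chi_+S}$ and $\|Dg\|/m(Dg)\le Ce^{2\kappa S}$ at every point.
\end{enumerate}
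\end{lemma}

\begin{proof}
Fix a smooth subbundle $F$ complementary to $E^u$, and let $\varepsilon>0$ be small. If $d(a,b)\le\varepsilon$, transversality gives a unique small vector $\xi\in F(a)$ with $\exp_a\xi\in B^u(b,1)$. Call this point $\pi(a,b)$. The vector $\xi$ tends to $0$ with $\varepsilon$, uniformly in $a$ and $b$.

Choose $n_0$ such that $f^{n_0}$ contracts stable distances by the factor $\varepsilon$. Put $n=S+n_0$ and
$$h_n=f^nhf^{-n},\qquad g_n(a)=\pi(a,h_n(a)),\qquad g=f^{-n}g_nf^n .$$
Claim (1) is clear.

Locally $h_n$ takes values in a single unstable plaque. So $g_n$ is locally the projection from one $C^1$ plaque to another along the discs $\exp_aF(a)$, and it is $C^1$ by the implicit function theorem. Its derivative is determined by $(a,\xi)$ and by the planes $E^u(a)$ and $E^u(\exp_a\xi)$. It is therefore a continuous function of $(a,\xi)$, equal to the identity when $\xi=0$. For small $\varepsilon$, both $Dg_n$ and its inverse have norm at most $2$. Now \eqref{rates} gives (3).

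For (2), let $p\in B^u(z,\rho/2)$, $a=f^n(p)$, $b=h_n(a)$ and $b'=g_n(a)$. If $\varepsilon$ is small, the point $a'=[b',a]$ lies in $B^u(a,\rho/2)$. This ball is contained in $f^n(B^u(z,\rho))$. On it $h_n=[\,\cdot\,,b]$, by Lemma \ref{unique}. Hence $h_n(a')=b'$, that is, $g(p)=h(f^{-n}(a'))$. None of the conditions on $\varepsilon$ depends on $h$ or $z$.
\end{proof}

\begin{lemma}\label{interior}
Suppose that $B^u(z,1)\subset\B$, and let $h$ be a stable holonomy of depth $S$ on $B^u(z,1)$. Then
$$\diam h(B^u(z,\rho/16))\le C(1+S)\,e^{\sigma S}.$$
\end{lemma}

\begin{proof}
Let $g$ be given by Lemma \ref{smooth}. Let $J=|\det Dg|$, and let $K=Ce^{2\kappa S}$ be the bound for $\|Dg\|/m(Dg)$. Comparing singular values, we get
\begin{equation}\label{dil}
J\le K^{u-1}m(Dg)^u,\qquad \|Dg\|^u\le K^{u-1}J .
\end{equation}
Take a Lipschitz function $\varphi\ge0$ with $|\nabla\varphi|\le C$ that equals $1$ on $B^u(z,\rho/4)$ and is supported in $\overline B^u(z,\rho/3)$. On the leaf $W^u(h(z))$ define
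$$\psi(y)=\Big(\sum_{g(p)=y}\varphi(p)^u\Big)^{1/u}.$$

The support of $\varphi$ is compact and $g$ is a local diffeomorphism. So near any point, $\psi$ is the $\ell^u$ norm of finitely many functions $\varphi\circ g_i^{-1}$, where the $g_i^{-1}$ are inverse branches of $g$. Thus $\psi$ is Lipschitz with compact support, and $|\nabla\psi|^u\le\sum_i|\nabla(\varphi\circ g_i^{-1})|^u$ almost everywhere. Changing variables and using \eqref{dil},
$$\int\psi^u=\int\varphi^uJ,\qquad
\int|\nabla\psi|^u\le\int|\nabla\varphi|^u\,m(Dg)^{-u}J\le CK^{u-1}.$$

The set $\{\psi\ne0\}$ is contained in $h(B^u(z,\rho))\subset\B$. By \eqref{mass} and Lemma \ref{measure}, its $\mu$-measure is at most $c_0/2$. So Lemma \ref{thin} gives $\int\varphi^uJ\le CK^{u-1}$. Using \eqref{dil} again,
\begin{equation}\label{energy}
\Big(\int_{B^u(z,\rho/4)}\|Dg\|^u\Big)^{1/u}\le CK^{2(u-1)/u}\le Ce^{\sigma S}.
\end{equation}

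It remains to pass to a pointwise bound. Let $E=\{|v|<\rho/8\}$, so that $B^u(z,\rho/16)\subset\phi_z(E)\subset B^u(z,\rho/4)$. On $E$ consider
$$w(v)=d^u\big(g(\phi_z(v)),g(z)\big).$$
We have $|\nabla w|\le2\|Dg\|\le Ce^{\chi_+S}$. Hence there is $k\le C(1+S)$ such that $|w(v)-w_k(v)|\le1$ for all $v$. By \eqref{means} and \eqref{energy}, $|w_k(v)-w_0|\le Cke^{\sigma S}$. Since $w(0)=0$, it follows that $w\le C(1+S)e^{\sigma S}$. Finally, $h$ is within distance $1$ of $g$.
\end{proof}

We now extend the estimate up to the boundary of a ball. The boundary is allowed to leave $\B$, and this is what will give transitivity.

\begin{proposition}\label{ball}
Suppose that $B^u(x,R)\subset\B$, and let $h$ be a stable holonomy of depth $S$ on $P=\overline B^u(x,R)$. Then
$$\diam h(P)\le C(1+R)(1+S)^3e^{\sigma S}.$$
\end{proposition}

\begin{proof}
Let $\gamma:[0,\ell]\to P$ be a shortest path from a point of $P$ to $x$, parametrized by arc length. Then
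$$B^u(\gamma(t),t)\subset B^u(x,R)\quad\text{for all }t.$$
The part of $\gamma$ with $t\ge1$ is covered by at most $C(1+R)$ balls to which Lemma \ref{interior} applies. The part with $t\le e^{-\chi_+S}$ has length at most $1$ after applying $f^S$, so its image under $h$ has diameter at most $4$ by Lemma \ref{unique}. What is left is covered by at most $C(1+S)$ intervals $I=[t,2t]\cap[0,\ell]$ with $t\le1$. It is enough to prove that
\begin{equation}\label{dyadic}
\diam h(\gamma(I))\le C(1+S)^2e^{\sigma S}.
\end{equation}

Fix $\tau\in I$ and let $z=\gamma(\tau)$. Let $m^*(a)$ be the minimum of $m(Df|_{E^u})$ on $\overline B^u(a,1)$, and put $m_n=\prod_{0\le i<n}m^*(f^i(z))$. By \eqref{rates}, for $r\le1$,
$$B^u(f(a),m^*(a)r)\subset f(B^u(a,r))\subset B^u(f(a),e^\kappa m^*(a)r).$$
By induction we obtain:
\begin{itemize}
\item $f^n(B^u(z,t))\supset B^u(f^n(z),\min\{1,tm_n\})$;
\item $f^n(B^u(z,r))\subset B^u(f^n(z),re^{\kappa n}m_n)$, provided that $re^{\kappa n}m_n\le1$.
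\end{itemize}

Let $n=n(\tau)$ be the first integer $n\ge0$ such that $tm_n\ge1$ or $n=S$. Then $tm_n\le e^{\chi_+}$. Put
$$r_n=\frac{\rho}{16}\,t\,e^{-\chi_+-\kappa n},\qquad I_\tau=I\cap(\tau-r_n,\tau+r_n).$$
By the second inclusion, $f^n(\gamma(I_\tau))\subset B^u(f^n(z),\rho/16)$. If $n<S$, the first inclusion gives $B^u(f^n(z),1)\subset f^n(B^u(x,R))\subset\B$, and we apply Lemma \ref{interior} to $f^nhf^{-n}$. If $n=S$, we apply Lemma \ref{unique} to it. In both cases, going back by $f^{-n}$,
$$\diam h(\gamma(I_\tau))\le C(1+S)\,e^{\sigma(S-n)-\chi_-n}.$$

For each $n\le S$ choose a maximal $r_n$-separated subset of $\{\tau\in I:n(\tau)=n\}$. It has at most $Ce^{\kappa n}$ points. The corresponding intervals $I_\tau$, for all $n$ together, cover the connected set $I$. Therefore
$$\diam h(\gamma(I))\le C(1+S)\,e^{\sigma S}\sum_{n=0}^Se^{(\kappa-\sigma-\chi_-)n},$$
and \eqref{kappa} gives \eqref{dyadic}.
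\end{proof}

\section{Proof of transitivity: the attractor is the whole manifold}\label{sec:trans}

We first express the estimates in terms of displacement.

\begin{lemma}\label{exponents}
There are $\theta_u,\theta_s>0$ with $\theta_u\theta_s<1$ such that:
\begin{enumerate}
\item If $B^u(x,R)\subset\B$, the image of $\overline B^u(x,R)$ under a stable holonomy of displacement at most $D$ has diameter at most $C(1+R)(1+D)^{\theta_u}$.
\item The image of any ball $\overline B^s(x,R)$ under an unstable holonomy of displacement at most $D$ has diameter at most $C(1+R)(1+D)^{\theta_s}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Proposition \ref{ball} gives (1) for any $\theta_u>\sigma^u/\chi^s_-$. Lemma \ref{crude}, applied to $f^{-1}$, gives (2) for any $\theta_s>(\chi^s_+-\chi^s_-)/\chi^u_-$. This is enough under the hypothesis of Theorem \ref{main2}. Under that of Theorem \ref{main3}, $M$ is a mixing attractor of $f^{-1}$. Then Proposition \ref{ball}, applied to $f^{-1}$, gives (2) for any $\theta_s>\sigma^s/\chi^u_-$.
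\end{proof}

Fix $P=\overline B^u(x,R)$. Let $Z$ be the set of points $q\in W^s(x)$ for which there is a stable holonomy $h_q$ on $P$ with $h_q(x)=q$. This holonomy is unique by Lemma \ref{unique}, and $h_x$ is the identity. As in \cite{dL}, we enlarge $Z$ by one local product at a time.

\begin{lemma}\label{step}
For every $D$ there is $\delta>0$ such that, if $q\in Z$ and $h_q(P)\subset\overline B^u(q,D)$, then $B^s(q,\delta)\subset Z$. Moreover, if $P'\subset Z$ is compact, the numbers
$$D_u=\sup_{p\in P,\,q\in P'}d^u(q,h_q(p)),\qquad D_s=\sup_{p\in P,\,q\in P'}d^s(p,h_q(p))$$
are finite, and for each $p\in P$ the map $q\mapsto h_q(p)$ is an unstable holonomy on $P'$.
\end{lemma}

\begin{proof}
Take $n\ge0$ with $De^{-\chi^u_-n}\le1$, and let $\delta=e^{-\chi^s_+n}$. For $q'\in B^s(q,\delta)$ the formula
$$h_{q'}(p)=f^n\big[f^{-n}(h_q(p)),\,f^{-n}(q')\big]$$
defines a stable holonomy on $P$ that sends $x$ to $q'$. For fixed $p$ it is a continuous function of $q'$ with values in $W^s(p)$. Also
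$$d^u(q',h_{q'}(p))\le2e^{\chi^u_+n},\qquad d^s(h_q(p),h_{q'}(p))\le2 .$$
The remaining claims follow by covering $P'$ with finitely many such balls.
\end{proof}

The process could stop only if the sets $h_q(P)$ became unbounded while $q$ stays bounded. Lemma \ref{exponents} prevents this.

\begin{lemma}\label{complete}
If $B^u(x,R)\subset\B$, then $Z=W^s(x)$.
\end{lemma}

\begin{proof}
Suppose that $P'=\overline B^s(x,R')$ is contained in $Z$, and let $D_u,D_s$ be as in Lemma \ref{step}. For $q\in P'$, the holonomy $h_q$ has displacement at most $D_s$ and sends $x$ to $q$. For $p\in P$, the holonomy $q\mapsto h_q(p)$ has displacement at most $D_u$ and sends $x$ to $p$. By Lemma \ref{exponents},
$$1+D_u\le C(1+R)(1+D_s)^{\theta_u},\qquad 1+D_s\le C(1+R')(1+D_u)^{\theta_s}.$$
Both numbers are finite, so
$$(1+D_u)^{1-\theta_u\theta_s}\le C(1+R)(1+R')^{\theta_u}.$$

Let $R^*$ be the supremum of the radii $R'\ge0$ with $\overline B^s(x,R')\subset Z$, and suppose that it is finite. Then $D_u$ has one bound for all these radii. Lemma \ref{step} gives a single $\delta>0$ with $B^s(x,R'+\delta)\subset Z$ for all of them. This contradicts the definition of $R^*$.
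\end{proof}

The next statement contains the transitivity claim of Theorem \ref{main2}.

\begin{theorem}\label{transitive}
We have $\Lambda=\B=M$.
\end{theorem}

\begin{proof}
Let $x\in\B$ and suppose that $W^u(x)\not\subset\B$. Let $p$ be a point of the closed set $W^u(x)\setminus\B$ that is nearest to $x$, and put $R=d^u(x,p)$. Then $B^u(x,R)\subset\B$. Choose $q\in W^s(x)\cap\Lambda$. By Lemma \ref{complete}, $h_q$ is defined on $\overline B^u(x,R)$. The point $h_q(p)$ lies in $W^u(q)\subset\Lambda$ and also in $W^s(p)$. So $p\in\B$, a contradiction.

Thus $\B$ is a union of unstable leaves as well as of stable leaves. It therefore contains every product box that it meets, and $\B=M$ because $M$ is connected. By compactness, $M=f^n(M)$ lies in any given neighborhood of $\Lambda$ for large $n$. Hence $\Lambda=M$.
\end{proof}

\section{Proof of Theorems \ref{main1}, \ref{main2} and \ref{main3}: a polynomial product structure}\label{sec:prod}

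Lemma \ref{complete} now applies to every unstable ball. So for all $x\in M$ and $q\in W^s(x)$ there is a map
$$h_{x,q}:W^u(x)\to W^u(q),\qquad h_{x,q}(x)=q,$$
that is a stable holonomy on each compact set. By Lemma \ref{unique} it is a homeomorphism with inverse $h_{q,x}$.

For $p\in W^u(x)$, the map $q\mapsto h_{x,q}(p)$ goes from $W^s(x)$ to $W^s(p)$, sends $x$ to $p$, and is an unstable holonomy on each compact set by Lemma \ref{step}. Exchanging $x$ and $p$ gives its inverse, so it is a homeomorphism too.

Fix $x$, and define $\Phi:W^u(x)\times W^s(x)\to M$ by $\Phi(p,q)=h_{x,q}(p)$.

\begin{lemma}\label{cover}
The map $\Phi$ is the universal covering of $M$. The lifted unstable and stable leaves are the sets $W^u(x)\times\{q\}$ and $\{p\}\times W^s(x)$.
\end{lemma}

\begin{proof}
Let $z=\Phi(p_0,q_0)$, and consider the connected, relatively compact open sets
$$V^u=\{p:\Phi(p,q_0)\in B^u(z,1)\},\qquad V^s=\{q:\Phi(p_0,q)\in B^s(z,1)\}.$$
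On $V^u\times V^s$ we have
$$\Phi(p,q)=[\Phi(p,q_0),\Phi(p_0,q)].$$
Indeed, for fixed $q$ both sides are stable holonomies on $V^u$, and they agree at $p_0$. So $\Phi$ maps $V^u\times V^s$ homeomorphically onto an open set containing the ball of radius $1/2$ around $z$. This holds at every point, so $\Phi$ is onto and the balls of radius $1/4$ are evenly covered. The domain of $\Phi$ is simply connected. Finally, $\Phi$ maps each set in the statement homeomorphically onto a leaf.
\end{proof}

We lift the metric by $\Phi$. The following completes the hypothesis of Theorem \ref{ham}.

\begin{theorem}\label{poly}
The diffeomorphism $f$ has polynomial global product structure.
\end{theorem}

\begin{proof}
By Lemma \ref{cover}, each lifted unstable leaf meets each lifted stable leaf exactly once. Join two points $y,y'$ of the cover by a chain
$$y=z_1,\ z_2,\ \dots,\ z_N=y',\qquad z_i=(p_i,q_i),$$
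with $d(z_i,z_{i+1})<1/2$ and $N\le 3d(y,y')+2$. Define $P_i$ and $P'_i$ by
$$P_i\times\{q_i\}=\overline B^u(z_i,1),\qquad \{p_i\}\times P_i'=\overline B^s(z_i,1).$$
The proof of Lemma \ref{cover} shows that $z_{i+1}\in P_i\times P_i'$. So $P_i$ meets $P_{i+1}$, and $P'_i$ meets $P'_{i+1}$. Let $P=\bigcup P_i$ and $P'=\bigcup P_i'$, and put
$$D_u=\sup_{q\in P'}\diam(P\times\{q\}),\qquad D_s=\sup_{p\in P}\diam(\{p\}\times P').$$
These numbers are finite by Lemma \ref{step}.

For $q\in P'$, the set $P_i\times\{q\}$ is the image of $\overline B^u(z_i,1)$ under a stable holonomy of displacement at most $D_s$. Apply Lemma \ref{exponents} to each $i$ and add the results. Do the same for the stable balls. This gives
$$1+D_u\le CN(1+D_s)^{\theta_u},\qquad 1+D_s\le CN(1+D_u)^{\theta_s}.$$
Since $\theta_u\theta_s<1$, both $D_u$ and $D_s$ are bounded by a fixed polynomial in $N$. The intersection point $(p_1,q_N)$ is at unstable distance at most $D_u$ from $y$, and at stable distance at most $D_s$ from $y'$.
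\end{proof}

\begin{proof}[Proof of Theorems \ref{main2} and \ref{main3}]
By Theorem \ref{transitive} an iterate of the original map is transitive, so the map is transitive as well. It has the same foliations as its iterates. By Theorems \ref{poly} and \ref{ham} it is algebraic. For the last sentence of Theorem \ref{main3}, note that $\kappa^u\le\chi^u_-/4$ implies $\sigma^u<\chi^u_-$, and likewise for the stable bundle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The functions $\log\big(\|Df^n|_{E^u}\|/m(Df^n|_{E^u})\big)$ form a continuous subadditive sequence. By \cite{Sc}, its uniform growth rate $\kappa^u$ is the supremum of its growth rates for ergodic measures. For such a measure, the rate is the difference between the largest and the smallest positive Lyapunov exponent. For a $C^{1+\alpha}$ diffeomorphism, the exponents of an ergodic hyperbolic measure are limits of the exponents of periodic orbits \cite{WS} (see also \cite{K}). So the hypothesis gives $\kappa^u=0$, and Theorem \ref{main2} applies.
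\end{proof}

\section{Almost conformal diffeomorphisms that are not pinched}\label{sec:ex}

We finish by checking that our hypotheses do not imply \eqref{pinched}. Let $A$ be the automorphism of $\T^4$ given by two copies of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. In orthonormal coordinates near the origin, $A=e^{\ell X}$ with $\ell>0$ and $X=\operatorname{diag}(1,1,-1,-1)$.

Fix $T>0$ and a smooth function $\zeta:\R\to[0,1]$ that equals $1$ on $(-\infty,-2]$ and $0$ on $[-1,\infty)$. For small $\delta>0$ put
$$t(z)=T\zeta(\delta\log|z|),\qquad G(z)=e^{t(z)X}z,$$
with $t(0)=T$. The map $G$ is smooth and is the identity for $|z|\ge e^{-1/\delta}$, so it extends to $\T^4$. Since $|z|\,|\nabla t(z)|=O(\delta)$, we have $DG=e^{tX}(I+O(\delta))$. Thus $G$ is a local diffeomorphism homotopic to the identity, and hence a diffeomorphism.

Let $f=A\circ G$. Then
$$Df=e^{(\ell+t)X}(I+O(\delta)).$$
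Cones of width $O(\delta)$ around the unstable and stable planes of $A$ are invariant under $Df$ and $Df^{-1}$ respectively. In these cones, lengths are multiplied by $e^{\ell+t}(1+O(\delta))$. So $f$ is Anosov with $u=s=2$, and on both bundles
$$\kappa=O(\delta),\qquad \chi_-\ge\ell-O(\delta),\qquad \chi_+\le\ell+T+O(\delta).$$
For small $\delta$, the inequalities of Theorems \ref{main2} and \ref{main3} hold.

On the other hand, the origin has exponents $\pm(\ell+T)$. Any other given periodic orbit of $A$ is untouched for small $\delta$, and keeps the exponents $\pm\ell$. So the left side of \eqref{pinched} is at least $T^2$, while the right side is at most $\ell^2$. For $T>\ell$, our inequalities and the failure of \eqref{pinched} persist in a $C^1$ neighborhood of $f$. This neighborhood contains maps with four different exponents at the origin, and those are not uniformly quasiconformal on either bundle.

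\end{document}
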